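\documentclass[10pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{lemone}{Lemma 1}
\newtheorem*{lemtwo}{Lemma 2}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{remone}{Remark 1}
\newtheorem*{remtwo}{Remark 2}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\oo}{\mathfrak o}
\newcommand{\pp}{\mathfrak p}
\newcommand{\Fb}{\overline F}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\CC}{\mathcal C}
\newcommand{\RR}{\mathcal R}
\newcommand{\sw}{\operatorname{sw}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dlog}{\operatorname{dlog}}
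\newcommand{\nsh}{\nu_{\rm sh}}
\newcommand{\nlg}{\nu_{\rm lg}}
\newcommand{\numero}[1]{\vskip3mm\noindent{\bf #1.} --- }

\title{Optimal integrability of orbital integrals over $\mathbb F_q((t))$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a local field of characteristic $p>0$, and let $G$ be a connected reductive $F$-group. Let $\eta_G$ be the absolute value of the Weyl discriminant, corrected by the Swan conductor of the centralizer. For $G=GL(N)$, Lemaire proved that orbital integrals are $O(\eta_G^{-1/2})$ and that $\eta_G^{-1/2-\epsilon}$ is locally integrable when $N(N-1)\epsilon<1$. We show that the exact condition is $N\epsilon<1$. More generally, for every $G$ and every $p$, we prove local integrability for $\epsilon<\epsilon_G$, where $\epsilon_G$ is an explicit rational number. For quasi-split $G$ this range is optimal, and we find the volume of the sublevel sets of $\eta_G$ up to a bounded factor. If the centre is smooth, $\epsilon_G$ is the inverse of the Coxeter number, as in characteristic zero. Otherwise it can be smaller.
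\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\numero{1.1} Convergence arguments in local harmonic analysis usually rest on an invariant function which dominates the orbital integrals and is somewhat better than locally integrable. In characteristic zero this function is the inverse square root of the Weyl discriminant. In small characteristic it must be corrected by a term measuring wild ramification. The purpose of this paper is to find out exactly how integrable the corrected function is, with no restriction on the characteristic.

\numero{1.2} Let $F$ be a non-Archimedean local field, with ring of integers $\oo$, residue field $\mathbb F_q$, normalized valuation $v$ and absolute value $|\cdot|=q^{-v}$. Let $G$ be a connected reductive $F$-group which is not a torus. We write $X$ for the character lattice of a maximal torus, $\Phi\subset X$ for the absolute root system, $W$ for its Weyl group, and $h$ for the largest Coxeter number of an irreducible component of $\Phi$.

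Let $G_{\rm reg}$ be the open set of regular semisimple elements. The complement of $G_{\rm reg}(F)$ in $G(F)$ has measure zero. For $\gamma\in G_{\rm reg}(F)$, with connected centralizer $T=T_\gamma$, put
\[
D_G(\gamma)=\prod_{\alpha\in\Phi}(1-\alpha(\gamma)),\qquad
\OO_\gamma(f)=\int_{G(F)/T(F)}f(g\gamma g^{-1})\,\frac{dg}{dt}\quad (f\in C_c^\infty(G(F))).
\]
Here $dg$ is a fixed Haar measure, and $dt$ gives volume $1$ to the maximal compact subgroup $T_c$ of $T(F)$.

When $F$ has characteristic zero, Harish-Chandra \cite[Theorems 14 and 15]{HC} showed that $|D_G(\gamma)|^{1/2}\OO_\gamma(f)$ is bounded and that $|D_G|^{-1/2-\epsilon}$ is locally integrable for small $\epsilon>0$. The admissible $\epsilon$ are governed by the log canonical threshold of the Coxeter arrangement, which gives the range $\epsilon<1/h$. See Glazer, Gordon and Hendel \cite{GGH}.

\numero{1.3} From now on $F$ has characteristic $p>0$. There may be infinitely many conjugacy classes of maximal tori, and $|D_G|^{-1/2}$ need not be locally integrable. For an $F$-torus $T$, let $\sw(T)$ be the Swan conductor of the Galois representation $X^*(T)\otimes\Q$. We define
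\[
\eta_G(\gamma)=|D_G(\gamma)|\,q^{\sw(T_\gamma)},\qquad \gamma\in G_{\rm reg}(F).
\]
For $G=GL(N)$ this is the normalization factor of Lemaire \cite[1.6 and 4.1]{L}, which for $N=2$ goes back to Jacquet and Langlands \cite{JL}. The main results of \cite[1.7]{L} are that, for $G=GL(N)$,
\begin{enumerate}
\item $\eta_G(\gamma)^{1/2}\OO_\gamma(f)$ is bounded for each $f\in C_c^\infty(G(F))$;
\item $\eta_G^{-1/2-\epsilon}$ is locally integrable if $N(N-1)\epsilon<1$.
\end{enumerate}
Lemaire proves the same statements on the Lie algebra. He also defines $\eta_G$ on certain inseparable elements, which form a set of measure zero. His measures on tori differ from ours by factors bounded above and below.

\numero{1.4} The question has been taken up again in connection with characters. Aizenbud, Gourevitch, Kazhdan and Sayag \cite{AGKS1} use a majorant $\kappa$ on $GL(N)$ which is comparable to $\eta_G^{-1/2}$. They prove its local integrability when $p>N/2$, or assuming resolution of singularities. With Avni they then removed these hypotheses \cite{AAGKS1}. The same five authors treat unitary groups for odd $p$ in \cite{AAGKS2}, and obtain orbital integrals in $L^{1+\epsilon}_{\rm loc}$ for an unspecified $\epsilon>0$. For general groups there are integrability theorems for characters when $p$ is large \cite{CGH}, and, with explicit exponents, under hypotheses which include $p\nmid|W|$ \cite{T}. These works do not determine the best exponent in 1.3.(2) for small $p$.

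\numero{1.5} In 3.3 we attach to $G$ a rational number $\epsilon_G>0$ and an integer $m_G\ge1$. The first depends only on $p$ and the root datum. The second depends also on the Galois action on the Dynkin diagram. Our main result is the following.

\begin{thmone}
For every compact set $\Omega\subset G(F)$ there is a constant $C$ such that, for all real $k\ge0$,
\[
\vol\{\gamma\in\Omega\cap G_{\rm reg}(F):\eta_G(\gamma)\le q^{-k}\}\le C\,(1+k)^{m_G-1}\,q^{-(\frac12+\epsilon_G)k}.
\]
If $G$ is quasi-split and $\Omega$ is a neighbourhood of $1$, the opposite inequality holds with another constant $C>0$.
\end{thmone}

Let $Z$ be the $p$-primary torsion subgroup of $X/\Z\Phi$. It vanishes if and only if the centre of $G$ is smooth.

\begin{thmtwo}
\begin{enumerate}
\item[(i)] One always has $\frac1{h+2}\le\epsilon_G\le\frac1h$. If $Z=0$, then $\epsilon_G=\frac1h$.
\item[(ii)] If $\Phi$ is irreducible of rank $n$ and $Z\ne0$, then $\epsilon_G$ is given by the table
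\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{l|l|l}
\Phi & Z & \epsilon_G\\ \hline
A_n,\ D_n,\ E_6,\ E_7 & \bigoplus_j\Z/p^{a_j} & \bigl(n-\sum_j(1-p^{-a_j})\bigr)/(nh)\\
C_n\ (n\ge2) & \Z/2 & 1/(2n+2)\\
B_n\ (n\ge4\text{ even}) & \Z/2 & (n-1)/(n(2n-1))\\
B_n\ (n\ge3\text{ odd}) & \Z/2 & (2n-1)/(4n^2)
\end{array}
\]
\item[(iii)] If $\Phi$ is irreducible, then $m_G=1$, except when $Z=0$ and $(\Phi,p)$ is one of $(B_n,2)$, $(C_n,2)$ with $n\ge2$, $(F_4,2)$, $(G_2,3)$. In these cases $m_G=2$.
\end{enumerate}
\end{thmtwo}

\numero{1.6} The proof of Theorem 1 requires the bound 1.3.(1) for arbitrary $G$, and we prove it in 5.1. Together they give the following.

\begin{cor}
\begin{enumerate}
\item[(i)] The function $\eta_G^{-1/2-\epsilon}$ is locally integrable for $0\le\epsilon<\epsilon_G$. For $f\in C_c^\infty(G(F))$, the function $\gamma\mapsto\OO_\gamma(f)$ lies in $L^\tau_{\rm loc}(G(F))$ for $1\le\tau<1+2\epsilon_G$.
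\item[(ii)] Let $G$ be quasi-split. The first assertion of (i) fails for $\epsilon\ge\epsilon_G$. The second fails for $\tau\ge1+2\epsilon_G$ whenever $f\ge0$ and $f(1)>0$.
\item[(iii)] On $GL(N,F)$ and on its Lie algebra, $N\ge2$, the $(-\frac12-\epsilon)$-th power of Lemaire's factor, $\epsilon\ge0$, is locally integrable if and only if $N\epsilon<1$.
\end{enumerate}
\end{cor}

Since $m_{GL(N)}=1$, Theorem 1 also gives an endpoint estimate: on $GL(N,F)$, orbital integrals are locally in weak $L^{1+2/N}$. One might expect the exponent $1/h$ of characteristic zero to hold for all groups. This is false. For instance, if $p^a$ is the largest power of $p$ dividing $N$, then
\[
\epsilon_{PGL(N)}=\frac1N,\qquad \epsilon_{SL(N)}=\frac{N-2+p^{-a}}{N(N-1)}.
\]

When $G$ is not quasi-split, the upper bound of Theorem 1 holds but need not be attained. We find the exact order when $G(F)$ is compact (Remark 1 of 5.3). We do not determine it for the other groups that are not quasi-split.

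\numero{1.7} Lemaire's method is a descent near inseparable elements, based on the strata of Bushnell and Kutzko. Our proofs are independent of \cite{L} and use no descent. We apply the Weyl integration formula, with estimates that are uniform in the torus.

Section 2 contains the source of this uniformity. It is a bound, obtained from B\'ezout's inequality, for the volume of the rational points in a polydisc whose coordinates are defined only over an extension of $F$. We combine it with Kato's theorem on logarithmic differential forms to show that $\sum_Tq^{-s\sw(T)}$ converges for all $s>\frac12$. The value $s=1$ is that of the mass formulas of Serre \cite{S} and Kedlaya \cite{Ke}, but we need $s=\frac12+\epsilon_G$. The idea of reading such a sum as a volume is Serre's; for quotients by finite groups it was developed by Yasuda \cite{Y}.

Section 3 defines $\epsilon_G$ by minimizing a piecewise linear function. This function is submodular, which forces its minimizers to be $W$-invariant and leads to Theorem 2. Section 4 estimates the sublevel sets of $|D_G|$ on maximal tori. Section 5 applies the volume bound to charts of the Grothendieck--Springer resolution and proves Theorem 1.

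%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Volumes and a mass estimate}

\subsection{Conventions}
Let $F^s\subset\Fb$ be a separable and an algebraic closure of $F$, and let $\Gal_F=\Gal(F^s/F)$. We extend $v$ and $|\cdot|$ to $\Fb$, whose valuation ring is $\overline\oo$. For a finite extension $E/F$ we use the notation $\oo_E$, $\pp_E$. We write $a\ll b$ if $a\le Cb$ for a constant $C$, and $a\asymp b$ if $a\ll b\ll a$.

Let $Y$ be a smooth $F$-variety and $\omega$ a form of top degree on an open subset of $Y_{\Fb}$. In $F$-analytic coordinates $\omega=\phi\,dy_1\wedge\dots\wedge dy_n$, where $\phi$ takes values in $\Fb$. We denote by $|\omega|$ the measure $|\phi|\,dy_1\cdots dy_n$, with $\vol(\oo)=1$. The points of $Y(F)$ lying in a nowhere dense Zariski closed subset of $Y_{\Fb}$ form a null set.

\subsection{Rational points in a polydisc}

\begin{lem}
Let $d\ge1$ and $M\le d$. Let $Y\subset\mathbb A^M_F$ be a smooth closed subvariety of pure dimension $n$, such that $Y(\Fb)$ is the zero set of polynomials over $\Fb$ of degree $\le d$. Let $E/F$ be a Galois extension of degree $\le d$. Let $f_i=P_i/R$ for $1\le i\le n$, where $P_i$ and $R$ are polynomials over $E$ of degree $\le d$. Then, for all $b_1,\dots,b_n>0$,
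\[
\int_{\{y\in Y(F)\,:\,R(y)\ne0,\ |f_i(y)|\le b_i\}}|df_1\wedge\dots\wedge df_n|\le C_d\,b_1\cdots b_n,
\]
where $C_d$ depends only on $d$.
\end{lem}

\begin{proof}
Divide $f_i$ by an element of $E^\times$ whose absolute value is the largest one not exceeding $b_i$. This reduces us to $b_i=1$. Multiply $P_i$ and $R$ by $\prod_{\sigma\ne1}\sigma(R)$, where $\sigma$ runs over $\Gal(E/F)$. The domain of integration does not change, $R$ now has coefficients in $F$, and all degrees are $\le d^2$.

Let $(e_j)$ be an $\oo$-basis of $\oo_E$. Write $f_i=\sum_je_jf_{ij}$, where $f_{ij}=P_{ij}/R$ and $P_{ij}$ has coefficients in $F$. On the domain of integration all the $f_{ij}$ take values in $\oo$, and
\[
|df_1\wedge\dots\wedge df_n|\le\sum_{j_1,\dots,j_n}|df_{1j_1}\wedge\dots\wedge df_{nj_n}|.
\]
Fix one of these at most $d^n$ terms, and put $g=(f_{1j_1},\dots,f_{nj_n})$. By the change of variables formula, its integral is at most the integral over $a\in\oo^n$ of the number of points of $g^{-1}(a)$ at which $g$ is \'etale. Such points are isolated solutions of a system of equations of degree $\le d^2$ in $M$ variables. By B\'ezout's inequality there are at most $d^{2M}$ of them.
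\end{proof}

\subsection{Tori}
In 2.3 and 2.4, $X$ is any lattice of rank $r$, and $\Gamma\subset GL(X)$ is a finite group. Let $\RR$ be the set of continuous homomorphisms $\rho:\Gal_F\to\Gamma$. Each $\rho$ defines an $F$-torus $T_\rho$, and we write $\sw(\rho)=\sw(T_\rho)$. All these tori have the same group of geometric points $\Hom(X,\Fb^\times)$. A point $t$ belongs to $T_\rho(F)$ if and only if its values lie in $F^s$ and
\[
(\rho(\sigma)\chi)(t)=\sigma(\chi(t)),\qquad \sigma\in\Gal_F,\ \chi\in X.\tag{1}
\]
It belongs to $T_{\rho,c}$ if, in addition, all the $\chi(t)$ are units.

Let $x_1,\dots,x_r$ be the characters in a basis of $X$. The form $\omega=\dlog x_1\wedge\dots\wedge\dlog x_r$ is independent of the basis up to sign, and $|\omega|$ is a Haar measure on each $T_\rho(F)$. Uniformly in $\rho$,
\[
|\omega|(T_{\rho,c})\asymp q^{-\sw(\rho)/2}.\tag{2}
\]
Indeed, let $\mathcal T$ be the N\'eron model of $T_\rho$, and let $\omega_{\mathcal T}$ generate its invariant forms of top degree. The theorem of Chai, Yu and de Shalit \cite[Theorems 11.3 and 12.1]{CY} says that $\omega=c\,\omega_{\mathcal T}$, where $2v(c)$ is the Artin conductor of $\rho$. This conductor lies between $\sw(\rho)$ and $\sw(\rho)+r$. Next, $|\omega_{\mathcal T}|(\mathcal T^0(\oo))=q^{-r}\#\mathcal T^0(\mathbb F_q)$ lies between $(1-q^{-1})^r$ and $(1+q^{-1})^r$. Finally, the Kottwitz homomorphism embeds $T_{\rho,c}/\mathcal T^0(\oo)$ in the torsion subgroup of the inertia coinvariants of $\Hom(X,\Z)$ \cite[Chapter 11]{KP}. The order of this group is bounded because $\Gamma$ has finitely many subgroups. This proves (2).

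Choose a finite $\Gamma$-stable set $\Sigma$ which generates $X$ as a monoid. It gives a closed embedding of $T_\rho$ into the $F$-vector space obtained by twisting $F^\Sigma$ by $\rho$. After a linear change of coordinates over the splitting field of $T_\rho$, this embedding does not depend on $\rho$. So, for fixed $f_1,\dots,f_r$ in the group ring $\Fp[X]$, the lemma of 2.2 gives, uniformly in $\rho$ and in $b_i>0$,
\[
\int_{\{t\in T_\rho(F)\,:\,|f_i(t)|\le b_i\}}|df_1\wedge\dots\wedge df_r|\ll b_1\cdots b_r.\tag{3}
\]

For a single torus, estimates of the following kind are given by \cite{GH}. We need uniformity in $\rho$.

\begin{lem}
Let $f\in\Fp[X]$ be nonzero. There is $c>0$ such that, uniformly in $\rho\in\RR$ and $0<u<1$,
\[
|\omega|\{t\in T_{\rho,c}:|f(t)|\le u\}\ll u^c.
\]
\end{lem}

\begin{proof}
After multiplying by a character, we may assume that $f\in\Fp[x_1,\dots,x_r]$. We use induction on the degree. If $f$ is constant, the set is empty. If $f$ is not constant and all its partial derivatives vanish, then $f=g^p$ and we apply the induction hypothesis to $g$.

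Otherwise we may assume that $g=\partial f/\partial x_1\ne0$. The part of the set where $|g|\le u^{1/2}$ is handled by induction. On the remaining part,
\[
|\omega|\le u^{-1/2}|df\wedge dx_2\wedge\dots\wedge dx_r|,
\]
so this part has measure $\ll u^{1/2}$ by (3).
\end{proof}

\subsection{The mass estimate}
Let $K$ be a finitely generated field of transcendence degree $r$ over $\Fp$. The Cartier operator acts on $\Omega^r_K$. It is compatible with finite separable extensions of $K$, and it fixes the forms $\dlog f_1\wedge\dots\wedge\dlog f_r$ with $f_i\in K^\times$. By a theorem of Kato (\cite{Ka}, see also \cite[Theorem 2.1]{BK}), these forms generate additively the group of all fixed elements.

\begin{prop}
For $k\ge0$ one has
\[
\sum_{\rho\in\RR,\ \sw(\rho)\le k}q^{-\sw(\rho)/2}\ll(1+k)^{r+1}.
\]
Consequently $\sum_{\rho\in\RR}q^{-s\sw(\rho)}$ converges for every $s>\frac12$.
\end{prop}

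\begin{proof}
The group $\Gamma$ acts on $\omega$ through $\det:\Gamma\to\{\pm1\}$, so it fixes $\omega$ if $p=2$. If $p$ is odd, replace $X$ by $X\oplus\det$. The Swan conductors do not change, because quadratic characters are tame. It is therefore enough to prove the bound $(1+k)^r$ when $\Gamma$ fixes $\omega$.

Let $L$ be the fraction field of $\Fp[X]$. Then $K=L^\Gamma$ is the fraction field of $\Fp[X]^\Gamma$. The form $\omega$ belongs to $(\Omega^r_L)^\Gamma=\Omega^r_K$ and is fixed by the Cartier operator. Kato's theorem and multilinearity give a finite sum
\[
\omega=\sum_j\pm\dlog f_{j1}\wedge\dots\wedge\dlog f_{jr},\qquad f_{ji}\in\Fp[X]^\Gamma\smallsetminus\{0\}.\tag{1}
\]
Since its components are invariant, $f_j=(f_{j1},\dots,f_{jr})$ defines an $F$-morphism $T_\rho\to\mathbb A^r$ for every $\rho$. It maps $T_{\rho,c}$ into $\oo^r$.

For an integer $n\ge0$, let $Y_\rho(n)$ be the set of $t\in T_{\rho,c}$ which have trivial stabilizer in $\Gamma$ and satisfy $|f_{ji}(t)|\ge q^{-n}$ for all $i,j$. By 2.3.(1), a point with trivial stabilizer determines $\rho$. Thus the $Y_\rho(n)$ are pairwise disjoint subsets of $\Hom(X,\Fb^\times)$. The number of isolated points in a geometric fibre of $f_j$ is bounded. By (1) and the change of variables formula, applied to all $\rho$ at once,
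\[
\sum_{\rho\in\RR}|\omega|(Y_\rho(n))\ll\int_{q^{-n}\le|y_i|\le1}\frac{dy_1\cdots dy_r}{|y_1\cdots y_r|}\le(1+n)^r.\tag{2}
\]

Points with nontrivial stabilizer form a null set. So the lemma of 2.3 gives $c>0$ such that $|\omega|(T_{\rho,c}\smallsetminus Y_\rho(n))\ll q^{-cn}$, uniformly in $\rho$. By 2.3.(2), we can choose $n\ll1+k$ such that $Y_\rho(n)$ has at least half the measure of $T_{\rho,c}$ whenever $\sw(\rho)\le k$. The result now follows from (2) and 2.3.(2).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The invariants $\epsilon_G$ and $m_G$}

We return to $G$. Fix a maximal $F$-torus $S$. If $G$ is quasi-split, we take $S$ inside a Borel subgroup defined over $F$. Let $X=X^*(S)$, let $r$ be its rank, and let $\Gamma\subset GL(X)$ be the finite group generated by $W$ and the image of $\Gal_F$. We write $|\cdot|_p$ for the $p$-adic absolute value on $\Q$, and $X_{(p)}=X\otimes\Z_{(p)}$.

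\subsection{Weighted families}
A \emph{weighted family} is a finite family $\mathbf x=(\chi_i,n_i)$ with $\chi_i\in X$ and $n_i\in\R_{\ge0}$. It should be thought of as the system of conditions $v(\chi_i(t)-1)\ge n_i$ on a point $t$ of the torus. For $s>0$, consider the $\Z_{(p)}$-module
\[
\Lambda_s(\mathbf x)=\Bigl\{\sum_ic_i\chi_i:\ c_i\in\Q,\ s|c_i|_p\le n_i\Bigr\}\subset X\otimes\Q.
\]
Two families are \emph{equivalent} if they have the same modules $\Lambda_s$. A pair $(\chi,n)$ is \emph{dominated} by $\mathbf x$ if $n=0$ or $\chi\in\Lambda_n(\mathbf x)$. Since $\Lambda_s$ decreases with $s$ and $\Lambda_{ps}=p\Lambda_s$, adjoining a dominated pair gives an equivalent family. Hence two families are equivalent if and only if each dominates all members of the other.

Let $M_s(\mathbf x)$ be the image of $\Lambda_s(\mathbf x)$ in $(X\otimes\Q)/X_{(p)}$. It is a finite $p$-group. Put
\[
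A(\mathbf x)=(p-1)\int_0^\infty\log_p\#M_s(\mathbf x)\,ds.
\]
If the $\chi_i$ are linearly independent in $X/pX$, then $\log_p\#M_s(\mathbf x)=\sum_i\#\{a\ge1:sp^a\le n_i\}$. In that case
\[
A(\mathbf x)=\sum_in_i.\tag{1}
\]

We identify an element $\nu$ of the orthant $\R_{\ge0}^\Phi$ with the family $(\alpha,\nu_\alpha)_{\alpha\in\Phi}$. The function $\nu\mapsto A(\nu)$ is $\Gamma$-invariant. Let $\vee$ and $\wedge$ denote the pointwise maximum and minimum. We have
\[
M_s(\nu\vee\nu')=M_s(\nu)+M_s(\nu'),\qquad M_s(\nu\wedge\nu')\subset M_s(\nu)\cap M_s(\nu').
\]
So $A$ is submodular:
\[
A(\nu\vee\nu')+A(\nu\wedge\nu')\le A(\nu)+A(\nu').\tag{2}
\]

\subsection{Reduction to a basis}

\begin{lem}
The orthant $\R_{\ge0}^\Phi$ is a finite union of closed rational polyhedral cones with the following property. To each cone are attached elements $\chi_1,\dots,\chi_r\in X$ forming a basis of $X_{(p)}$, and rational linear forms $n_1,\dots,n_r$, nonnegative on the cone, such that for every $\nu$ in the cone:
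\begin{enumerate}
\item[(a)] the family $(\chi_i,n_i(\nu))$ is equivalent to $\nu$, and hence $A(\nu)=\sum_in_i(\nu)$;
\item[(b)] if $t\in\Hom(X,\overline\oo^\times)$ satisfies $v(\alpha(t)-1)\ge\nu_\alpha$ for all $\alpha\in\Phi$, then $v(\chi_i(t)-1)\ge n_i(\nu)$ for all $i$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\beta_1,\dots,\beta_n\in\Phi$ be a basis of $\Q\Phi$, and write each root as $\alpha=\sum_ic_{\alpha i}\beta_i$. Consider the cone defined by the inequalities $|c_{\alpha i}|_p\,\nu_\alpha\le\nu_{\beta_i}$. If all the $\nu_\alpha$ are positive, then $\nu$ lies in the cone of any basis maximizing $|\det(\beta_1,\dots,\beta_n)|_p\prod_i\nu_{\beta_i}$, as one sees by replacing $\beta_i$ with $\alpha$. These finitely many closed cones therefore cover the orthant. On each of them the family $(\beta_i,\nu_{\beta_i})$ is equivalent to $\nu$ and satisfies (b).

Suppose that on some cone we have a family $(\chi_i,n_i)_{i\le n}$ with these two properties, where the $\chi_i$ form a basis of $\Q\Phi$. Suppose that they are dependent in $X/pX$. Write
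\[
\sum_ib_i\chi_i=p\chi',\qquad\chi'\in X,\quad0\le b_i<p,
\]
with the $b_i$ not all zero. Subdivide the cone according to the index $j$ for which $n_j$ is the least of the $n_i$ with $b_i\ne0$. Then replace $(\chi_j,n_j)$ by $(\chi',n_j/p)$.

The displayed relation shows that the new pair is dominated by the old family, and the old pair by the new family. Property (b) is preserved because
\[
(\chi'(t)-1)^p=\prod_i\chi_i(t)^{b_i}-1.
\]
The index of $\sum_i\Z\chi_i$ in $X\cap\Q\Phi$ is multiplied by $b_j/p$, so its $p$-part decreases. After finitely many steps the $\chi_i$ are independent in $X/pX$. We complete them to a basis of $X_{(p)}$ by elements of $X$ with weight $0$.
\end{proof}

\subsection{Minimal weights}
Put $\|\nu\|=\sum_\alpha|\nu_\alpha|$ for $\nu\in\R^\Phi$. By 3.2, the function $A$ is continuous, piecewise rational linear, and positive away from $0$. We define
\[
\epsilon_G=\min_{\nu\in\R^\Phi_{\ge0}\smallsetminus\{0\}}\frac{A(\nu)}{\|\nu\|}\in\Q_{>0},\qquad
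\MM=\{\nu\in\R_{\ge0}^\Phi:A(\nu)=\epsilon_G\|\nu\|\}.
\]
Let $\MM_F$ be the set of $\Gal_F$-invariant elements of $\MM$. Both sets are finite unions of rational polyhedral cones. We define
\[
m_G=\dim\MM_F.
\]

A $W$-invariant $\nu$ is constant on each simply laced component of $\Phi$. On any other component it takes a value $\nsh$ on the short roots and a value $\nlg$ on the long roots. Let $\ell\in\{2,3\}$ be the ratio of the squared lengths in that component. Let $\CC$ be the cone of $W$-invariant $\nu\in\R_{\ge0}^\Phi$ such that, on each component with two root lengths,
\[
|\ell|_p\,\nlg\le\nsh\le\nlg.\tag{1}
\]
Thus $\nsh=\nlg$ unless $p=\ell$.

\begin{prop}
One has $\MM\subset\CC$ and $m_G\ge1$.
\end{prop}

\begin{proof}
The function $A-\epsilon_G\|\cdot\|$ is nonnegative, and it is submodular by 3.1.(2). So its zero set $\MM$ is stable under $\vee$. It is also stable under $\Gamma$. The maximum of the $\Gamma$-translates of a nonzero element of $\MM$ is therefore a nonzero element of $\MM_F$, and $m_G\ge1$.

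Let $\nu\in\MM$. If $\alpha\in\Phi$ and $(\alpha,n)$ is dominated by $\nu$, then $n\le\nu_\alpha$. Otherwise, raising $\nu_\alpha$ to $n$ would increase $\|\nu\|$ without changing $A(\nu)$. It follows that $\nu_{-\alpha}=\nu_\alpha$. It also follows that, for every relation $c_0\alpha_0=c_1\alpha_1+c_2\alpha_2$ between roots with nonzero integers $c_i$,
\[
\frac{\nu_{\alpha_0}}{|c_0|_p}\ge\min\Bigl(\frac{\nu_{\alpha_1}}{|c_1|_p},\frac{\nu_{\alpha_2}}{|c_2|_p}\Bigr).\tag{2}
\]

Suppose that $\nu$ is not $W$-invariant. Then there are roots $\alpha$, $\beta$ and $\alpha'=s_\beta\alpha=\alpha-c\beta$ with $\nu_\alpha>\nu_{\alpha'}$. In particular $c\ne0$. The element $\mu=\nu\vee s_\beta\nu$ of $\MM$ satisfies $\mu_\alpha=\mu_{\alpha'}=\nu_\alpha$ and $\mu_\beta=\nu_\beta$. Applying (2) to $\mu$ and to the relation $c\beta=\alpha-\alpha'$, we get $\nu_\beta/|c|_p\ge\nu_\alpha$. Applying (2) to $\nu$ and to the relation $\alpha'=\alpha-c\beta$, we then get $\nu_{\alpha'}\ge\nu_\alpha$. This is a contradiction.

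Finally, in a component with two root lengths, choose a long root $\alpha$ and a short root $\beta$ with $\langle\alpha,\beta^\vee\rangle=\ell$. Then $\alpha-\beta$ is a short root. Applying (2) to $\alpha=\beta+(\alpha-\beta)$ and to $\ell\beta=\alpha-s_\beta\alpha$ gives (1).
\end{proof}

\subsection{Proof of Theorem 2}
By 3.3 it is enough to minimize $A(\nu)/\|\nu\|$ on $\CC$. Let $\nu\in\CC$, and let $\Delta$ be a set of simple roots. The coefficient of a short simple root in a long root is divisible by $\ell$. So 3.3.(1) implies that $\nu$ is equivalent to $(\alpha,\nu_\alpha)_{\alpha\in\Delta}$.

View $Z$ as a subgroup of $\Q\Phi/\Z_{(p)}\Phi=\bigoplus_{\alpha\in\Delta}(\Q/\Z_{(p)})\alpha$. The image of $\Lambda_s(\nu)$ in this direct sum consists of the elements $\sum z_\alpha\alpha$ such that $s\cdot{\rm order}(z_\alpha)\le\nu_\alpha$ whenever $z_\alpha\ne0$. This image maps onto $M_s(\nu)$, and the kernel is its intersection $Z_s(\nu)$ with $Z$. The computation that gave 3.1.(1) now gives
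\[
A(\nu)=\sum_{\alpha\in\Delta}\nu_\alpha-L(\nu),\qquad L(\nu)=(p-1)\int_0^\infty\log_p\#Z_s(\nu)\,ds.\tag{1}
\]
Let $h_\alpha$ be the Coxeter number of the component containing $\alpha$. In that component, the number of roots of a given length is $h_\alpha$ times the number of simple roots of that length. Hence
\[
\|\nu\|=\sum_{\alpha\in\Delta}h_\alpha\nu_\alpha.\tag{2}
\]

Formulas (1) and (2) show that $\epsilon_G\le1/h$. If $Z=0$, equality holds, and $\MM$ consists of the elements of $\CC$ supported on the components with Coxeter number $h$. This also proves (iii) when $Z=0$.

Now let $\Phi$ be irreducible of rank $n$, with $Z\ne0$. If $\Phi$ is simply laced, $\CC$ is the ray through the constant function $1$. For $Z=\bigoplus_j\Z/p^{a_j}$ we get $L(1)=\sum_j(1-p^{-a_j})$, which gives the first line of the table.

If $\Phi$ is not simply laced, it is of type $B_n$ or $C_n$, and we have $p=2$, $h=2n$ and $Z=\{0,z\}$. Then $L(\nu)=\frac12\min\{\nu_\alpha:z_\alpha\ne0\}$. In the usual numbering, $z=\frac12\alpha_n$ for $C_n$, where $\alpha_n$ is long, and $z=\frac12\sum_ii\alpha_i$ for $B_n$, where $\alpha_n$ is short. Normalize $\nsh=1$ and put $y=\nlg\in[1,2]$. Then $2nA(\nu)/\|\nu\|$ equals
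\[
1-\frac{y/2}{n-1+y},\qquad1-\frac{y/2}{(n-1)y+1},\qquad1-\frac{1/2}{(n-1)y+1}
\]
for $C_n$, for $B_n$ with $n$ even, and for $B_n$ with $n$ odd, respectively. The minimum is attained only at $y=2$ in the first two cases, and only at $y=1$ in the third. This completes (ii) and (iii).

It remains to show that $\epsilon_G\ge1/(h+2)$. The group $Z$ is contained in the direct sum of the corresponding groups for the simply connected simple factors. By (1), we may therefore assume that $G$ is simply connected and $\Phi$ is irreducible. For $B_n$ and $C_n$ the inequality is read off the table. In the simply laced case it is equivalent to $L(1)\le2n/(h+2)$. This holds because $L(1)$ is at most $\frac n{n+1}$, $1$, $\frac23$, $\frac12$ in types $A_n$, $D_n$, $E_6$, $E_7$, respectively. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The discriminant on a maximal torus}

\subsection{Maximal tori}
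For each maximal $F$-torus $T$, choose $g_T\in G(F^s)$ with $T=g_TSg_T^{-1}$. This identifies $X^*(T)$ with $X$, the roots of $T$ with $\Phi$, and $T$ with $T_\rho$ for some $\rho=\rho_T\in\RR$. Modulo $W$, the homomorphism $\rho_T$ is the Galois action coming from $S$. By the proposition of 3.3, \emph{the set of $\rho_T$-invariant elements of $\MM$ is $\MM_F$, for every $T$}.

If $\rho_T=\rho_{T'}$, then conjugation by $g=g_{T'}g_T^{-1}$ is an $F$-isomorphism $T\to T'$. The cocycle $g^{-1}\sigma(g)$ takes values in $T$, and its class in $H^1(F,T)$ determines $T'$ up to $G(F)$-conjugacy. By Tate--Nakayama duality, $\#H^1(F,T)=\#H^1(\rho_T(\Gal_F),X)$, which is bounded. Let $\mathfrak T$ be a set of representatives, containing $S$, for the $G(F)$-conjugacy classes of maximal $F$-tori. The proposition of 2.4 gives
\[
\sum_{T\in\mathfrak T}q^{-s\sw(T)}<\infty\qquad(s>\tfrac12).\tag{1}
\]

\subsection{The subgroups $T[\nu]$}
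For $\nu\in\R_{\ge0}^\Phi$, consider the open subgroup
\[
T[\nu]=\{t\in T_c:\ v(\alpha(t)-1)\ge\nu_\alpha\text{ for all }\alpha\in\Phi\}.
\]

\begin{lemone}
One has $|\omega|(T[\nu])\ll q^{-A(\nu)}$, uniformly in $T$ and $\nu$.
\end{lemone}

\begin{proof}
Take $\chi_i$ and $n_i=n_i(\nu)$ as in 3.2. There are finitely many possibilities for the $\chi_i$. Their determinant is prime to $p$, so $|\omega|=|d\chi_1\wedge\dots\wedge d\chi_r|$ on $T_c$. By (b), the group $T[\nu]$ is contained in the set where $|\chi_i-1|\le q^{-n_i}$ for all $i$. Apply 2.3.(3) to $f_i=\chi_i-1$, and use (a).
\end{proof}

Fix an integer $d_0\ge1$ such that all the linear forms $n_i$ of 3.2 are integral on $d_0\Z^\Phi$.

\begin{lemtwo}
Fix $T$. For $\rho_T$-invariant $\nu\in d_0\Z_{\ge0}^\Phi$, one has $|\omega|(T[\nu])\gg q^{-A(\nu)}$, uniformly in $\nu$.
\end{lemtwo}

\begin{proof}
We may restrict $\nu$ to one of the cones of 3.2, so that the $\chi_i$ are fixed. Let $E$ be the splitting field of $T$. The group $1+\pp_E$ is a $\Z_p$-module, and the $\chi_i$ form a basis of $X_{(p)}$. So the functions $x_i=\chi_i-1$ identify the subgroup $T(E)_+=\Hom(X,1+\pp_E)$ of $T(E)$ with $(\pp_E)^{\oplus r}$. If $\chi=\sum_jc_j\chi_j\in X$, then on $T(E)_+$
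\[
\chi-1=\prod_j(1+x_j)^{c_j}-1\in\Fp[[x_1,\dots,x_r]].
\]
For $c_j\ne0$, the series $(1+x_j)^{c_j}-1$ is divisible by $x_j^{1/|c_j|_p}$. Writing $n_j=n_j(\nu)$, we obtain:
\begin{enumerate}
\item[(1)] if $(\chi,n)$ is dominated by $\nu$, every monomial $\prod_jx_j^{a_j}$ of $\chi-1$ satisfies $\sum_ja_jn_j\ge n$.
\end{enumerate}

We next construct coordinates defined over $F$. Let $(e_j)$ be an $\oo$-basis of $\oo_E$. Each $x_i$ is an $E$-linear combination of the functions ${\rm Tr}_{E/F}(e_jx_i)\in F[T]$. Expanding $dx_1\wedge\dots\wedge dx_r$, we find $\lambda_1,\dots,\lambda_r$ among the $e_j$ such that the functions
\[
y_i={\rm Tr}_{E/F}(\lambda_ix_i)=\sum_{\sigma\in\Gal(E/F)}\sigma(\lambda_i)\,(\rho_T(\sigma)\chi_i-1)
\]
have nonzero Jacobian determinant $\delta\in\oo_E$ with respect to $x$ at $x=0$. They do not depend on $\nu$.

We use Hensel's lemma in the following form.
\begin{enumerate}
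\item[(2)] Let $g\in\oo_E[[x_1,\dots,x_r]]^r$ satisfy $g(0)=0$ and have Jacobian determinant $\delta$ at $0$. On the ball $(\delta\pp_E)^{\oplus r}$, the map $g$ is injective and its Jacobian has absolute value $|\delta|$. The image of this ball contains $(\delta^2\pp_E)^{\oplus r}$.
\end{enumerate}
In particular $y=(y_i)$ is injective on the set $\mathcal B$ of $t\in T(E)_+$ with $|x_i(t)|<|\delta|$ for all $i$. This set is Galois-stable, since it is also defined by $|\chi(t)-1|<|\delta|$ for all $\chi\in X$. Hence a point $t\in\mathcal B$ with $y(t)\in F^r$ belongs to $T(F)$. On $\mathcal B\cap T(F)$ we have $|\omega|=|\delta|^{-1}|dy_1\wedge\dots\wedge dy_r|$.

Choose $z_i\in F$ with $v(z_i)=n_i$. Since $\nu$ is $\rho_T$-invariant, the modules $\Lambda_s(\nu)$ are Galois-stable, so $(\rho_T(\sigma)\chi_i,n_i)$ is dominated by $\nu$. By (1), the series
\[
g_i(\xi)=z_i^{-1}\,y_i(z_1\xi_1,\dots,z_r\xi_r)
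\]
have coefficients in $\oo_E$. Their Jacobian determinant at $0$ is again $\delta$.

By (2), every $a\in F^r$ with $|a_i|<|\delta|^2q^{-n_i}$ for all $i$ is of the form $y(t)$, where $t\in T(E)_+$ and $|x_i(t)|<|\delta|q^{-n_i}$. This point lies in $\mathcal B$, hence in $T(F)$. It lies in $T[\nu]$ by (1), applied to the pairs $(\alpha,\nu_\alpha)$. Thus $|\omega|(T[\nu])\gg q^{-\sum n_i}=q^{-A(\nu)}$.
\end{proof}

\subsection{Sublevel sets of the discriminant}

\begin{prop}
\begin{enumerate}
\item[(i)] Uniformly in $T$, in $t_0\in T(F)$ and in $k\ge0$,
\[
|\omega|\{t\in t_0T_c:|D_G(t)|\le q^{-k}\}\ll(1+k)^{m_G-1}q^{-\epsilon_Gk}.
\]
\item[(ii)] Fix $T$, an open subgroup $V\subset T_c$ and a real number $a\ge0$. For $k\ge0$,
\[
\int_{\{t\in V\,:\,|D_G(t)|\le q^{-k}\}}|D_G(t)|^a\,|\omega|\gg(1+k)^{m_G-1}q^{-(a+\epsilon_G)k}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Write $\epsilon=\epsilon_G$ and $m=m_G$.

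(i) To a regular $t\in t_0T_c$ attach $\nu_\alpha=\max(0,v(\alpha(t)-1))$. This $\nu$ is $\rho_T$-invariant, lies in the lattice $|\Gamma|^{-1}\Z^\Phi$, and satisfies $\|\nu\|\ge v(D_G(t))$. Two elements of $t_0T_c$ with the same $\nu$ have their quotient in $T[\nu]$. By Lemma 1 of 4.2, the measure to be estimated is
\[
\ll\sum_\nu q^{-\epsilon\|\nu\|-\phi(\nu)},\qquad\phi(\nu)=A(\nu)-\epsilon\|\nu\|,\tag{1}
\]
where $\nu$ runs over the $\rho_T$-invariant lattice points of the orthant with $\|\nu\|\ge k$.

The $\rho_T$-invariant part of the orthant is a finite union of polyhedral cones on which $\phi$ is linear and nonnegative. Write $\nu$ as a nonnegative combination of the generators of such a cone, and keep only the generators on which $\phi$ vanishes. By 4.1 this gives $\mu\in\MM_F$, and $\|\nu-\mu\|\ll\phi(\nu)$. The constant is uniform in $T$, because it depends only on the subgroup $\rho_T(\Gal_F)$ of $\Gamma$.

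Let $i,j\ge0$ be integers. If $j\le\|\nu\|<j+1$ and $i\le\phi(\nu)<i+1$, then $\nu$ is within distance $O(1+i)$ of the slice $\{\mu\in\MM_F:\|\mu\|=j\}$. This slice is covered by $O((1+j)^{m-1})$ unit balls. So (1) is
\[
\ll\sum_{j>k-1}\ \sum_{i\ge0}(1+j)^{m-1}(1+i)^{|\Phi|}q^{-\epsilon j-i}\ll(1+k)^{m-1}q^{-\epsilon k}.
\]

(ii) Choose a rational polyhedral cone of dimension $m$ in $\MM_F$. In it, choose linearly independent elements $\mu_1,\dots,\mu_m\in d_0\Z^\Phi$ having the same norm $b$. For an integer $j\ge0$, let
\[
\mathcal N_j=\Bigl\{\sum_ij_i\mu_i:\ j_i\in\Z_{\ge0},\ \sum_ij_i=j\Bigr\},
\]
so that $\#\mathcal N_j\asymp(1+j)^{m-1}$. For $\nu\in\mathcal N_j$ we have $|D_G|\le q^{-bj}$ on the group $V_\nu=V\cap T[\nu]$. Its index in $T[\nu]$ is at most $[T_c:V]$. Lemma 2 of 4.2 gives
\[
\sum_{\nu\in\mathcal N_j}|\omega|(V_\nu)\gg\#\mathcal N_j\,q^{-\epsilon bj}.
\]
On the other hand $T[\nu]\cap T[\nu']=T[\nu\vee\nu']$, and
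\[
A(\nu\vee\nu')\ge\epsilon\|\nu\vee\nu'\|=\epsilon bj+\tfrac\epsilon2\|\nu-\nu'\|.
\]
So Lemma 1 of 4.2 gives
\[
\sum_{\nu,\nu'\in\mathcal N_j}|\omega|(V_\nu\cap V_{\nu'})\ll\#\mathcal N_j\,q^{-\epsilon bj}.
\]
By the Cauchy--Schwarz inequality, the union of the $V_\nu$ has measure $\gg\#\mathcal N_j\,q^{-\epsilon bj}$. Taking $j=\lceil k/b\rceil$ proves (ii) for $a=0$.

By this lower bound and (i), there is $k_0$, independent of $k$, such that the part of $\{t\in V:|D_G(t)|\le q^{-k}\}$ where $|D_G|\le q^{-k-k_0}$ has at most half its measure. On the remaining part $|D_G|\gg q^{-k}$. This proves (ii) for all $a$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Results on the group}

\subsection{The volume of an orbit in a compact set}
Let $E_0$ be the splitting field of $S$. Choose a Borel subgroup $B=SU$ over $E_0$, defined over $F$ if $G$ is quasi-split, and let $U^-$ be the opposite unipotent group. Fix a Chevalley model of $(G,B,S)$ over $\oo_{E_0}$, root coordinates on $U^-$ and $U$, and integral representatives $\dot w$ of the elements of $W$. Let $dx$ and $du$ be the standard volume forms in these coordinates on $U^-$ and $U$. We may take $dg=|\omega_G|$, where $\omega_G$ is the invariant form equal to $dx\wedge du\wedge\omega$ at the identity.

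For a maximal torus $T$, let $\omega_{G/T}$ be the quotient of $\omega_G$ by $\omega$. For regular $\gamma\in T(F)$ and compact $\Omega\subset G(F)$, put
\[
J(\gamma,\Omega)=|\omega_{G/T}|\{g\in G(F)/T(F):g\gamma g^{-1}\in\Omega\}.
\]

\begin{prop}
Fix a compact set $\Omega\subset G(F)$.
\begin{enumerate}
\item[(i)] One has $J(\gamma,\Omega)\ll|D_G(\gamma)|^{-1/2}$, uniformly in $\gamma\in G_{\rm reg}(F)$.
\item[(ii)] The regular $\gamma\in T(F)$ with $J(\gamma,\Omega)\ne0$ lie in a number of cosets of $T_c$ which is bounded independently of $T$.
\item[(iii)] If $G$ is quasi-split and $\Omega$ is a neighbourhood of $1$, there is an open subgroup $V\subset S_c$ such that $J(\gamma,\Omega)\gg|D_G(\gamma)|^{-1/2}$ for regular $\gamma\in V$.
\end{enumerate}
\end{prop}

\begin{proof}
The open immersions $U^-\times U\to G/S$, $(x,u')\mapsto\dot wxu'S$, pull $\omega_{G/S}$ back to $\pm dx\wedge du'$. Indeed a nowhere vanishing volume form on affine space is a constant multiple of the standard one, and the constant is computed at the origin.

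Let $s\in S$ be regular. The map $u'\mapsto u=s^{-1}u'su'^{-1}$ is triangular for the height filtration of $U$. It is an automorphism of the variety $U$, with inverse regular in $s$, and with constant Jacobian $\prod_{\alpha>0}(\alpha(s)^{-1}-1)$. Thus $(x,u)$ are also coordinates on these charts of $G/S$. In these coordinates the map $gS\mapsto gsg^{-1}$ is
\[
\psi_w(x,u,s)=(\dot wx)\,su\,(\dot wx)^{-1},
\]
and
\[
\omega_{G/S}=\pm\prod_{\alpha>0}(\alpha(s)^{-1}-1)^{-1}\,dx\wedge du.\tag{1}
\]
When $s$ stays in a bounded subset of $S(\Fb)$, the factor in (1) has absolute value $\asymp|D_G(s)|^{-1/2}$.

In the situation of (iii), the chart with $w=1$ is defined over $F$. We have $\psi_1(x,u,s)\in\Omega$ for all $(x,u,s)$ in a neighbourhood of the identity in $U^-(F)\times U(F)\times S(F)$. So (iii) follows from (1).

Now let $\gamma\in T(F)$ be regular, and put $s=g_T^{-1}\gamma g_T$. Let $E$ be the compositum of $E_0$ and the splitting field of $T$. Then $E/F$ is Galois of degree at most $|\Gamma|^2$, and $s\in S(E)$. Let $Y$ be the geometric conjugacy class of $\gamma$.

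The flag variety of the Chevalley model is proper, and the $W$-translates of the big cell form an open cover of it. So every point of $(G/B)(\Fb)$ is of the form $\dot wxB$ with $x\in U^-(\overline\oo)$. Every $y\in Y(F)\cap\Omega$ can therefore be written
\[
y=\psi_w(x,u,s),\qquad x\in U^-(\overline\oo),\quad u\in U(\Fb).\tag{2}
\]
Here $su$ lies in the bounded set $G(\overline\oo)\,\Omega\,G(\overline\oo)$. Since $B=S\times U$ is closed in $G$, both $s$ and $u$ lie in bounded sets that depend only on $\Omega$. For $\chi$ in a basis of $X$, the numbers $v(\chi(s))\in|\Gamma|^{-1}\Z$ are thus bounded. They determine the coset $\gamma T_c$, which proves (ii).

To prove (i), we may enlarge $\Omega$ and assume that it is open. By Fatou's lemma we may then assume that $s$ lies in the set $S_{\rm sr}$ of regular elements with trivial stabilizer in $W$. In that case $G/T\to Y$ and $G/S\to Y$ are isomorphisms. They carry $\omega_{G/T}$ and $\omega_{G/S}$ to the same form, up to sign.

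We check that the lemma of 2.2 applies uniformly in $\gamma$. Fix a closed embedding of $G$ in an affine space over $F$. As a set, $Y(\Fb)$ is a fibre of the Steinberg map $G\to S/W$, so it is defined by equations of bounded degree. Next, the map
\[
G/S\times S_{\rm sr}\to G\times_{S/W}S_{\rm sr},\qquad(gS,s)\mapsto(gsg^{-1},s),
\]
is injective on geometric points, and both sides are \'etale over $G$. So it is an open immersion. Hence $(x,u,s)\mapsto(\psi_w(x,u,s),s)$ is an immersion of $U^-\times U\times S_{\rm sr}$ into $G\times S$, defined over $E_0$. Its image has a finite open cover, on each member of which the coordinates of $x$ and $u$ are quotients $P_i/R$ of fixed elements of $E_0[G\times S]$, with $R$ nowhere zero there. Specializing at $s\in S(E)$, we get quotients of polynomials in $y$ of bounded degree, with coefficients in $E$.

Apply the lemma of 2.2 to each $w$ and each member of the cover. It shows that the points (2) have bounded measure for $|dx\wedge du|$. Together with (1), this proves (i).
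\end{proof}

\begin{cor}
For every $f\in C_c^\infty(G(F))$, the function $\eta_G(\gamma)^{1/2}\OO_\gamma(f)$ is bounded on $G_{\rm reg}(F)$.
\end{cor}

\begin{proof}
On $T=T_\gamma$ we have $dt=|\omega|/|\omega|(T_c)$. If $f$ is supported in $\Omega$, then 2.3.(2) and (i) give
\[
|\OO_\gamma(f)|\le\|f\|_\infty\,|\omega|(T_c)\,J(\gamma,\Omega)\ll q^{-\sw(T)/2}|D_G(\gamma)|^{-1/2}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem 1}
Let $\mathcal V(k)$ be the volume in the statement, and let $w_T=[N_{G(F)}(T):T(F)]$. The Weyl integration formula gives
\[
\mathcal V(k)=\sum_{T\in\mathfrak T}\frac1{w_T}\int_{\{t\in T(F)\,:\,|D_G(t)|\le q^{-k-\sw(T)}\}}|D_G(t)|\,J(t,\Omega)\,|\omega|.\tag{1}
\]
By parts (i) and (ii) of the proposition of 5.1, the integrand is $\ll q^{-(k+\sw(T))/2}$ and is supported on a bounded number of cosets of $T_c$. By part (i) of the proposition of 4.3,
\begin{align*}
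\mathcal V(k)&\ll\sum_{T\in\mathfrak T}(1+k+\sw(T))^{m_G-1}\,q^{-(\frac12+\epsilon_G)(k+\sw(T))}\\
&\le(1+k)^{m_G-1}q^{-(\frac12+\epsilon_G)k}\sum_{T\in\mathfrak T}(1+\sw(T))^{m_G-1}q^{-(\frac12+\epsilon_G)\sw(T)}.
\end{align*}
The last series converges by 4.1.(1), since $\epsilon_G>0$.

Suppose that $G$ is quasi-split and that $\Omega$ is a neighbourhood of $1$. In (1), keep only the torus $S$ and the subgroup $V$ given by part (iii) of the proposition of 5.1. The integrand is then $\gg|D_G(t)|^{1/2}$. Part (ii) of the proposition of 4.3, with $a=\frac12$, gives the lower bound. \qed

\subsection{Local integrability}
We prove the corollary of 1.6. On a compact set, the region where $\eta_G\ge1$ contributes a finite amount to the integral of $\eta_G^{-1/2-\epsilon}$. Since $\eta_G$ takes values in $q^\Z$, summation by parts shows that $\int_\Omega\eta_G^{-1/2-\epsilon}$ is finite if and only if
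\[
\sum_{k\ge0}q^{(\frac12+\epsilon)k}\,\mathcal V(k)<\infty.
\]
So the assertions about $\eta_G$ in (i) and (ii) follow from Theorem 1. The assertion about orbital integrals in (i) follows from the corollary of 5.1.

Let $G$ be quasi-split, and let $f\ge0$ with $f(1)>0$. Choose a compact neighbourhood $\Omega$ of $1$ on which $f=f(1)$, and take $V$ as in 5.1. Then $\OO_\gamma(f)\gg\eta_G(\gamma)^{-1/2}$ for all regular $\gamma$ conjugate to an element of $V$. The lower bound in 5.2 used only such elements. Hence $\int_\Omega\OO_\gamma(f)^\tau\,d\gamma=\infty$ for $\tau\ge1+2\epsilon_G$. This completes (ii).

For $G=GL(N)$ we have $Z=0$ and $h=N$, so $\epsilon_G=1/N$. On the regular semisimple elements of the Lie algebra $\mathfrak g$, Lemaire's factor is $\eta_{\mathfrak g}(\xi)=|{\rm disc}(\xi)|\,q^{\sw(T_\xi)}$ \cite[4.2]{L}, where ${\rm disc}(\xi)$ is the discriminant of the characteristic polynomial. For $\xi$ in a given compact set and $z\in F^\times$ small enough,
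\[
\eta_G(1+z\xi)=|z|^{N(N-1)}\eta_{\mathfrak g}(\xi).
\]
So both bounds of Theorem 1 carry over to $\mathfrak g(F)$, with $0$ in place of $1$. This proves (iii). \qed

\begin{remone}
The lower bound of Theorem 1 can fail when $G$ is not quasi-split. Suppose that $G(F)$ is compact, and take $\Omega=G(F)$. Then $J(t,\Omega)=\vol(G(F))/|\omega|(T_c)\asymp q^{\sw(T)/2}$. Insert this in 5.2.(1). The proposition of 4.3, with $a=1$, and 4.1.(1) give
\[
\mathcal V(k)\asymp(1+k)^{m_G-1}q^{-(1+\epsilon_G)k}.
\]
The exact range for such a group is therefore $\epsilon<\frac12+\epsilon_G$. \hfill$\blacksquare$
\end{remone}

\begin{remtwo}
Assume that the derived group of $G$ is simply connected. Let $\pi$ be an irreducible tempered representation, and let $\varphi$ be a matrix coefficient with $\varphi(1)\ne0$. Theorem A of \cite{AGKS2} states that if a certain truncation of the orbital integral of $|\varphi|$ lies in $L^\tau_{\rm loc}$, then the character of $\pi$ lies in $L^{\tau'}_{\rm loc}$ for $1<\tau'<\tau$. If $\pi$ is supercuspidal, $\varphi$ has compact support modulo the centre, so on each compact set the orbital integral of $|\varphi|$ agrees with that of a function in $C_c^\infty(G(F))$. The corollary of 1.6 then shows that the character of $\pi$ lies in $L^\tau_{\rm loc}$ for all $1\le\tau<1+2\epsilon_G$. \hfill$\blacksquare$
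\end{remtwo}

\end{document}
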